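\documentclass[]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cp}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Capacity and Spectral Optimality of the Hexagonal Lattice]{Capacity and Spectral Optimality of the Hexagonal Lattice for Gaussian Gabor Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, at every density and every signal-to-noise ratio, the hexagonal lattice is the unique lattice maximizing the Shannon capacity of the Gaussian Gabor system. It follows that, among all orthonormal or tight Gabor systems over lattices of a given non-critical density, the window closest to the Gaussian belongs to the hexagonal lattice. This is the pulse design proposed by Strohmer \& Beaver. For densities $\delta\geq 2$ and $\delta\leq 1/2$ we show more: the hexagonal lattice minimizes every convex functional of the spectrum. Near the critical density, the proof expands a determinant into a one-dimensional lattice gas and applies a Peierls argument.
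\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction.}
A Gabor system consists of the time-frequency shifts of one window along a lattice $\Lambda\subset\R^2$,
$$
\G(g,\Lambda)=\{\pi(\lambda)g \mid \lambda\in\Lambda\},\qquad \pi(x,\omega)g(t)=e^{2\pi i\omega t}g(t-x).
$$
Throughout, $g(t)=2^{1/4}e^{-\pi t^2}$, the volume of $\Lambda$ is $v$, and $\delta=1/v$ is its density. By the theorems of Lyubarskii \cite{Lyu} and Seip \& Wallst\'en \cite{SW}, the system is a frame for $\delta>1$ and a Riesz sequence for $\delta<1$. Its deviation from orthogonality is recorded by the Gram matrix
$$
G_\Lambda=\big(\langle \pi(\lambda')g,\pi(\lambda)g\rangle\big)_{\lambda,\lambda'\in\Lambda}.
$$
The \emph{spectral distribution} $\nu_\Lambda$ is the probability measure on $[0,\infty)$ defined by
$$
\int\varphi\,d\nu_\Lambda=\varphi(G_\Lambda)_{0,0}.
$$
It has mean $1$, and it is the limiting eigenvalue distribution of large finite sections of $G_\Lambda$. For $\delta\neq1$, the optimal frame or Riesz bounds $A\leq B$ are the smallest and the largest nonzero point of its support.

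The search for the best lattice of a given density comes from wireless communication. Le Floch, Alard \& Berrou \cite{FAB} proposed to transmit data with an orthogonalized Gaussian on a square lattice. Strohmer \& Beaver \cite{SB} observed that a hexagonal lattice does better. They used the condition number $B/A$ to gauge how much orthogonalization distorts the Gaussian, and conjectured that the hexagonal lattice minimizes it. Faulhuber \& Steinerberger \cite{FS} proved that the square lattice optimizes $A$ and $B$ among rectangular lattices of integer density, and conjectured that the hexagonal lattice optimizes both among all lattices. For even integer density, this was confirmed for $B$ by Faulhuber \cite{Fau}, using a theorem of Montgomery \cite{Mon}, and for $A$ by B\'etermin, Faulhuber \& Steinerberger \cite{BFS}. These proofs rest on Janssen's formulas \cite{Jan96}, which at integer density express $A$ and $B$ as extreme values of a theta function.

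The bounds $A$ and $B$ see only the two ends of the spectrum. The quantities one actually wants to optimize depend on all of it. One is the distance from $g$ to its orthogonalization. Another is the \emph{capacity}
$$
\Cp_z(\Lambda)=\int\log(1+zs)\,d\nu_\Lambda(s),\qquad z>0,
$$
the information per symbol that is carried by $\G(g,\Lambda)$ when independent Gaussian symbols are sent through white noise at signal-to-noise ratio $z$. We are not aware of any earlier result that identifies the best lattice for either quantity. We do so here for all real densities.

\section{Statement of results}

\subsection{Main result.}
We write $\Lambda_{\rm hex}$ for a hexagonal lattice of the same density as $\Lambda$.

\begin{theorem}[Main result]\label{main}
For every lattice $\Lambda\subset\R^2$, of any density $\delta>0$, and every $z>0$,
$$
\Cp_z(\Lambda)\leq\Cp_z(\Lambda_{\rm hex}),
$$
with equality only if $\Lambda$ is hexagonal.
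\end{theorem}

Two classical inequalities sit on the boundary of this family. Since
$$
\Cp_z(\Lambda)=z-\frac{z^2}{2}\sum_{\lambda\in\Lambda}e^{-\pi|\lambda|^2}+O(z^3),
$$
the limit $z\to0$ gives Montgomery's inequality for theta functions \cite{Mon} at all scales. At $\delta=1$, the limit $z\to\infty$ gives the inequality of Osgood, Phillips \& Sarnak \cite{OPS} for the determinant of the Laplacian on flat tori. Neither is used in the proof.

Having the result for all $z$ settles the design problem. For $\delta\neq1$, call a pair $(\psi,\Lambda)$ \emph{admissible} if $\Lambda$ has density $\delta$, $\|\psi\|_2=1$, and $\G(\psi,\Lambda)$ is orthonormal (if $\delta<1$) or a tight frame (if $\delta>1$).

\begin{corollary}[Optimal pulses]\label{cor}
Among all lattices of a fixed density $\delta>0$, the hexagonal lattice uniquely maximizes $\int s^p\,d\nu_\Lambda$ for $0<p<1$, uniquely minimizes it for $1<p<2$, and uniquely maximizes the entropy $-\int s\log s\,d\nu_\Lambda$. If $\delta\neq1$, then the minimum of $\|g-\psi\|_2$ over all admissible pairs $(\psi,\Lambda)$ is attained, and only with $\Lambda$ hexagonal.
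\end{corollary}

\subsection{Large redundancy.}
Away from the critical density, the criterion does not matter.

\begin{theorem}[Universal spectral optimality]\label{universal}
Let $\Lambda$ have density $\delta\geq2$ or $\delta\leq1/2$. For every continuous convex function $\varphi$ on $[0,\infty)$,
$$
\int\varphi\,d\nu_{\Lambda_{\rm hex}}\leq\int\varphi\,d\nu_\Lambda .
$$
If $\varphi$ is strictly convex, equality holds only if $\Lambda$ is hexagonal.
\end{theorem}

In other words, the hexagonal spectrum is majorized by every other one. For $\delta\geq2$, the frame operator has the spectral distribution of $\delta\,G_{\delta\Lambda}$ \cite{Jan95,RS}. The theorem therefore covers all its moments, the norm of the canonical dual window and, as limiting cases, both frame bounds. For even $\delta$ it extends the comparison of the maximum and minimum in \cite{Mon,Fau,BFS} to the whole distribution of values of the theta function.

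\subsection{Small redundancy.}
A duality reduces the remaining densities to $1\leq v\leq2$. Up to rotation, a lattice of volume $v$ has the form
$$
\Lambda=\sqrt{v/y}\,(\Z+\tau\Z),\qquad \tau=x+iy,\quad y>0,
$$
and we write $\Cp_z(\tau)$ for its capacity. The hexagonal lattice corresponds to $\tau_0=(1+i\sqrt3)/2$. We use three overlapping ranges of $v$, each with two heights $y_0$ and $y_1$:
\begin{equation}\label{ranges}
\begin{array}{c|ccc}
 & \text{I} & \text{II} & \text{III}\\ \hline
v & [1,\,1.2] & [1.2,\,1.5] & [1.5,\,2]\\
y_0 & 0.528 & 0.59 & 0.71\\
y_1 & 1.75 & 1.52 & 1.2
\end{array}
\end{equation}

\begin{theorem}[Shearing]\label{shear}
Let $v,y_0$ be as in \eqref{ranges}, $z>0$ and $y\geq y_0$. Then $\Cp_z(x+iy)$ is strictly increasing in $x\in[0,1/2]$.
\end{theorem}

\begin{theorem}[Elongated lattices]\label{tall}
Let $v,y_1$ be as in \eqref{ranges}, $z>0$ and $y\geq y_1$. Then $\Cp_z(x+iy)<\Cp_z(\tau_0)$ for all $x$.
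\end{theorem}

The way these two statements are combined goes back to the work of Rankin and Cassels on the Epstein zeta function \cite{Cas}. The difficulty is in Theorem \ref{shear}. There is no closed formula for $\nu_\Lambda$, and the spectrum reaches down to $0$ as $v\to1$, so the logarithm cannot be treated perturbatively. We use the Cauchy--Binet formula to write $\det(1+zG_\Lambda)$ as a sum of \emph{positive} terms, the partition function of a gas of particles on a line. Shearing the lattice rewards particles that touch, and a Peierls argument shows that this effect dominates all others, for every $z$. Expansions in a similar spirit are used for quantum Hall states on thin cylinders \cite{JLS}.

\subsection{Open problems.}
We have not proved Theorem \ref{universal} for $1/2<\delta<2$. In that range we obtain only the convex functions that are positive mixtures of $-\log(1+zs)$, up to affine terms. We expect the full statement to hold. It would also be interesting to know whether Theorem \ref{main} extends from lattices to arbitrary point sets. The coefficient of $z^2$ behaves as required, by the recent proof of universal energy optimality in the plane \cite{OAI}.

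\section{Preliminary reductions}

All decimal constants below come from evaluating the displayed elementary expressions, and are rounded in the safe direction.

\subsection{Explicit formulae.}
For $\mu=(m,n)\in\Z^2$ put
$$
Q_\tau(\mu)=\frac{(m+nx)^2}{y}+n^2y,\qquad t=\frac{\pi v}{2},\qquad \eps=e^{-2t/\sqrt3}.
$$
For $u\in\R$, define unitary operators on $\ell^2(\Z)$ by
$$
U_\mu(u)\,e_j=e^{2\pi i m(u+vj+vn/2)}\,e_{j+n}.
$$
They act fiberwise on $L^2([0,1];\ell^2(\Z))$ and satisfy $U_\mu U_{\mu'}=e^{\pi i v(mn'-m'n)}U_{\mu+\mu'}$. Let $\M$ be the von Neumann algebra they generate. It has the trace
$$
\tr Y=\int_0^1 Y(u)_{0,0}\,du,\qquad \tr U_0=1,\qquad \tr U_\mu=0\quad(\mu\neq0).
$$
The vectors $U_\mu e_0$ form an orthonormal basis. Hence each $\gamma\in SL_2(\Z)$ induces a trace-preserving automorphism $U_\mu\mapsto U_{\gamma\mu}$ of $\M$. We set
$$
T_\tau=\sum_{\mu\in\Z^2}e^{-tQ_\tau(\mu)}U_\mu,\qquad H_\tau=T_\tau-1,\qquad H_0=H_{\tau_0}.
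$$
In the basis $U_\mu e_0$, the operator $T_\tau$ has entries $e^{-tQ_\tau(\mu-\mu')}e^{\pi iv(mn'-m'n)}$. This is $G_\Lambda$, up to conjugation by a diagonal unitary and possibly complex conjugation. Therefore
$$
\int\varphi\,d\nu_\Lambda=\tr\varphi(T_\tau).
$$
The measure $\nu_\Lambda$ is unchanged when $\Lambda$ is rotated or reflected. As a function of $\tau$ it is thus invariant under $SL_2(\Z)$ and $\tau\mapsto-\bar\tau$, and every $\tau$ is equivalent to a point of
$$
\F=\{\tau \mid 0\leq x\leq 1/2,\ |\tau|\geq1\}.
$$
Poisson summation in $m$ gives the Ron--Shen factorization \cite{RS}
\begin{equation}\label{factor}
T_\tau(u)=C(u)^*C(u),\qquad C(u)_{k,j}=\Big(\frac{2y}{v}\Big)^{1/4}\exp\Big(\frac{\pi i\tau}{v}(k-u-vj)^2\Big),\quad k,j\in\Z.
\end{equation}

\subsection{Duality.}
Indicating the volume by a superscript, we have for every continuous $\varphi$ with $\varphi(0)=0$
\begin{equation}\label{dual}
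\tr\varphi\big(T^{(v)}_\tau\big)=v\,\tr\varphi\big(v^{-1}T^{(1/v)}_\tau\big).
\end{equation}
This is a form of the duality principle \cite{Jan95,RS}. To check it, let $\varphi(s)=s^p$ with $p\geq1$ an integer, and $Y=C(C^*C)^{p-1}$. The product $\overline{C_{k,j}}\,Y_{k,j}$ is a function $f$ of $u+vj-k$ alone, so
$$
\int_0^1\big((C^*C)^p\big)_{0,0}\,du=\int_\R f=\int_0^v\big((CC^*)^p\big)_{0,0}\,du.
$$
Since $C^{(v)}(u)_{k,j}=v^{-1/2}C^{(1/v)}(-u/v)_{j,k}$, this is \eqref{dual} for monomials. The general case follows by approximation. Consequently, it suffices to prove Theorems \ref{main} and \ref{universal} for $v\geq1$.

\subsection{A useful lemma.}
A continuous convex function on an interval is an affine function plus a positive mixture of the functions $(s-c)_+$. To compare two distributions with the same mean, it is therefore enough to test these. We will do so by means of
\begin{equation}\label{hinge}
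\tr(H-c)_+\geq\tr\big(P(H-c)\big)\qquad\text{for } P\in\M,\ 0\leq P\leq1,
\end{equation}
where equality holds for the spectral projection $P=1_{(c,\infty)}(H)$. Let
$$
\Psi(p)=\frac2\pi\sin\pi p,\qquad w_*=w-\sum_{m\geq2}w^{m^2}.
$$

\begin{lemma}\label{useful}
Let $0<w\leq\min(e^{-t/y},1/2)$. For each $p\in[0,1]$ there is $P\in\M$ with
$$
0\leq P\leq1,\qquad \tr P=p,\qquad \tr(PH_\tau)\geq w_*\Psi(p).
$$
Moreover, $\tr\varphi(H_\tau)\geq\int_0^1\varphi(2w_*\cos2\pi u)\,du$ for every continuous convex $\varphi$ on $[-1,\infty)$.
\end{lemma}

\begin{proof}
On $\R/\Z$, convolve the indicator function of $[-p/2,p/2]$ with the probability measure whose Fourier coefficients are $(we^{t/y})^{m^2}$. Let $P$ be the corresponding function of $U_{(1,0)}$. Since $|\sin\pi mp|\leq m\sin\pi p$,
$$
\tr(PH_\tau)=\sum_{m\geq1}2w^{m^2}\,\frac{\sin\pi mp}{\pi m}\geq w_*\Psi(p).
$$
If $p$ is the measure of the set where $2w_*\cos2\pi u>c$, then
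$$
\int_0^1(2w_*\cos2\pi u-c)_+\,du=w_*\Psi(p)-cp\leq\tr(H_\tau-c)_+
$$
by \eqref{hinge}. Both distributions have mean zero, and the second claim follows.
\end{proof}

\subsection{Deduction of the main result.}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorems \ref{universal}, \ref{shear} and \ref{tall}]
For $v\geq2$, apply Theorem \ref{universal} to $-\log(1+zs)$. Let $1\leq v\leq2$. By continuity and Theorem \ref{tall}, $\Cp_z$ attains its global maximum, and every maximizer $\tau\in\F$ has $y<y_1$. Theorem \ref{shear} forces $x=1/2$. Suppose $y>\sqrt3/2$. The equivalent point $1/\bar\tau$ has real part in $(0,1/2)$ and imaginary part
$$
\frac{y}{y^2+1/4}\geq\frac{y_1}{y_1^2+1/4}\geq y_0.
$$
By Theorem \ref{shear} it is not a maximizer, which is a contradiction. Thus $\tau=\tau_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from Theorem \ref{main}, from $\int s\,d\nu_\Lambda=1$, and from the formulas
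\begin{gather*}
s^p=c_p\int_0^\infty\frac{\log(1+zs)}{z^{1+p}}\,dz\quad(0<p<1),\qquad
s^p=c_p\int_0^\infty\frac{zs-\log(1+zs)}{z^{1+p}}\,dz\quad(1<p<2),\\
s\log s=\int_0^\infty\frac{s\log(1+z)-\log(1+zs)}{z^2}\,dz,
\end{gather*}
in which $c_p>0$. On a fixed lattice, the admissible window closest to $g$ is known \cite{JS,SB}. For $\delta<1$ it is the L\"owdin orthogonalization $\sum_\lambda(G_\Lambda^{-1/2})_{\lambda,0}\,\pi(\lambda)g$. For $\delta>1$ it is $\sqrt\delta\,S^{-1/2}g$, where $S$ is the frame operator. Hence
$$
\min_\psi\|g-\psi\|_2^2=2-2\sqrt{\max(1,\delta)}\int\sqrt s\,d\nu_\Lambda(s),
$$
and the case $p=1/2$ applies.
\end{proof}

\section{Proof of Theorem \ref{universal}}

Let $v\geq2$, so that $t\geq\pi$ and $\eps\leq0.02659$, and let $\tau\in\F\setminus\{\tau_0\}$. Fix $c\in\R$ and put $P=1_{(c,\infty)}(H_0)$ and $p=\tr P$. If $p\in\{0,1\}$, then \eqref{hinge} already gives $\tr(H_\tau-c)_+\geq\tr(H_0-c)_+$. For $0<p<1$ we will find $P'\in\M$ with
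\begin{equation}\label{goal}
0\leq P'\leq1,\qquad\tr P'=p,\qquad\tr(P'H_\tau)>\tr(PH_0).
\end{equation}
This gives $\tr(H_\tau-c)_+>\tr(H_0-c)_+$. The case $0<p<1$ occurs for an interval of values $c$, so the theorem follows, including its equality statement.

The map $(m,n)\mapsto(-n,m+n)$ splits $\Z^2\setminus\{0\}$ into orbits $O$ of six points, on which $N(O)=m^2+mn+n^2$ is constant. There is one orbit for each of $N=1,3,4$. All others have $N\geq7$, and at most $N$ of them share the same $N$. Call the first orbit $O_1$ and put $H_O=\sum_{\mu\in O}U_\mu$. Then
$$
H_0=\sum_O\eps^{N(O)}H_O,\qquad \sum_{O\neq O_1}\eps^{N(O)-1}\leq0.00073 .
$$

\begin{lem}[Fact 1]
We have $|\tr(PH_O)|\leq3.104\,\Psi(p)$ for all $O$, and $\tr(PH_{O_1})\geq0.997\,\Psi(p)$.
\end{lem}

\begin{proof}
Let $r=\min(p,1-p)$. From $\tr H_O=0$, $\|H_O\|\leq6$ and $\tr H_O^2=6$ we get
$$
|\tr(PH_O)|\leq\min\big(6r,\sqrt{6r(1-r)}\big).
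$$
On $(0,1/2]$ the function $r/\sin\pi r$ increases. The function $\sqrt{r(1-r)}/\sin\pi r$ decreases, because $\pi\cot\pi r\geq 1/r-1/(1-r)$. So the ratio of this minimum to $\Psi(r)$ is largest at $r=1/7$, where it is less than $3.104$.

By \eqref{hinge}, $P$ maximizes $\tr(P'H_0)$ among all $0\leq P'\leq 1$ of trace $p$. Lemma \ref{useful} with $\tau=\tau_0$ and $w=\eps$ therefore gives $\tr(PH_0)\geq0.99998\,\eps\Psi(p)$. Subtracting the other orbits leaves
$$
\tr(PH_{O_1})\geq(0.99998-3.104\cdot0.00073)\Psi(p)\geq0.997\,\Psi(p).\qedhere
$$
\end{proof}

Suppose first that $1/y\leq0.79$. For $w=e^{-0.79t}$ we have $w_*\geq3.14\,\eps$, while Fact 1 gives $\tr(PH_0)\leq3.11\,\eps\Psi(p)$. Lemma \ref{useful} provides \eqref{goal}.

In the remaining case we take $P'=P$. This projection is invariant under the automorphism of order six, so $\tr(PU_\mu)$ is constant on orbits, and
$$
\tr(PH_\tau)=\sum_Oa_O\tr(PH_O),\qquad a_O=\frac16\sum_{\mu\in O}e^{-tQ_\tau(\mu)}.
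$$
As $3.104/0.997<3.12$, it remains to prove the following inequality between Gaussian sums.

\begin{lem}[Fact 2]
If $t\geq\pi$, $\tau\in\F\setminus\{\tau_0\}$ and $1/y\geq0.79$, then
$$
\frac{a_{O_1}}{\eps}-1>3.12\,\Sigma,\qquad\text{where}\quad\Sigma=\frac1\eps\sum_{O\neq O_1}\big|a_O-\eps^{N(O)}\big|.
$$
\end{lem}

\begin{proof}
Let $d$ be the hyperbolic distance from $\tau$ to $\tau_0$, and put $s=\sinh d$, $\beta=2t/\sqrt3$ and $\beta_0=2\pi/\sqrt3$. Since $\cosh d\leq(1+y^2)/(\sqrt3y)\leq1.187$, we have $0<s\leq0.65$.

The form $Q_\tau$ has eigenvalues $e^{\pm d}$ relative to $Q_{\tau_0}$. On an orbit with $N(O)=N$, the exponent $tQ_\tau$ thus takes the values $N\beta(\cosh d-sX_j)$, where $X_j=\cos(\alpha+2\pi j/3)$ for $j=0,1,2$ and some angle $\alpha$. The $X_j$ are the roots of $4X^3-3X=\cos3\alpha$. For $b>0$, the derivative of $\sum_je^{bX_j}$ with respect to $\cos3\alpha$ is a quarter of a second divided difference of $be^{bX}$, hence positive. The extreme cases $\cos3\alpha=\pm1$ give
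\begin{equation}\label{twosided}
h(-N\beta s)\leq\frac{a_O}{\eps^N}\,e^{N\beta(\cosh d-1)}\leq h(N\beta s),\qquad h(b)=\frac{e^b+2e^{-b/2}}3 .
\end{equation}

\emph{The first orbit.} Let $\lambda(b)=\log h(-b)$. Then $\lambda(0)=\lambda'(0)=0$ and $\lambda''=\frac94\kappa(1-\kappa)$ with $\kappa=(1+2e^{3b/2})^{-1}$. In particular, $\lambda''$ and $\lambda(b)/b^2$ decrease for $b>0$. At $t=\pi$,
$$
\log(a_{O_1}/\eps)\geq L(s):=\lambda(\beta_0s)-\beta_0\big(\sqrt{1+s^2}-1\big).
$$
For $s\leq0.4$ we get $L(s)/s^2\geq\lambda(0.4\beta_0)/0.16-\beta_0/2\geq0.53$. On $[0.4,0.65]$ we have $L''\leq1.6-2.1<0$, and $L(0.4)\geq0.095$ and $L(0.65)\geq0.0889$. Hence
\begin{equation}\label{gain}
\frac{a_{O_1}}\eps-1\geq\begin{cases}0.53\,s^2&\text{if }s\leq0.4,\\0.092&\text{if }0.4\leq s\leq0.65.\end{cases}
\end{equation}
The left-hand side is a convex function of $t$ which vanishes at $t=0$. So \eqref{gain} persists for $t\geq\pi$.

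\emph{The other orbits for $s\leq0.4$.} The Taylor coefficients of $h$ are nonnegative, and $h(b)\geq1+b^2/4$. Also $a_O/\eps^N\geq e^{-N\beta(\cosh d-1)}\geq1-N\beta s^2/2$. Together with \eqref{twosided} this gives
$$
\frac{|a_O-\eps^N|}{\eps}\leq\eps^{N-1}\big(h(N\beta s)-1\big)\leq\frac{s^2}{0.16}\,e^{-(N-1)\beta}\big(h(0.4N\beta)-1\big).
$$
By Taylor's formula with integral remainder, $(h(b)-1)b^{-2}e^{-b}$ is decreasing. So is $\beta^2e^{-(0.6N-1)\beta}$ for $N\geq3$ and $\beta\geq\beta_0$. We may therefore put $\beta=\beta_0$. The orbits with $N=3$, $N=4$ and $N\geq7$ then contribute at most $0.0177$, $0.0021$ and $0.0001$ times $s^2/0.16$. Thus $3.12\,\Sigma\leq0.39\,s^2$.

\emph{The other orbits for $s\geq0.4$.} We list one point from each pair $\pm\mu$ outside $O_1\cup\{0\}$:
\begin{gather*}
Q_\tau(m,0)\geq0.79m^2\quad(m\geq2),\qquad Q_\tau(m,1)\geq2m\quad(m\geq1),\qquad Q_\tau(-m,1)\geq2m-1\quad(m\geq2),\\
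Q_\tau(m,n)\geq0.79(m+nx)^2+\tfrac{\sqrt3}2n^2\quad(n\geq2,\ m\in\Z).
\end{gather*}
All these values are at least $2$, so each term $e^{-tQ_\tau(\mu)}/\eps$ decreases in $t$. At $t=\pi$ the sum of $e^{-\pi Q_\tau(\mu)}$ over the list is at most $0.00203$, and $3\eps\geq0.0797$. Hence
$$
3.12\,\Sigma\leq3.12\Big(\frac{0.00203}{0.0797}+0.00073\Big)\leq0.082 .
$$
In both cases, comparison with \eqref{gain} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{shear}}\label{gas}

We write
$$
q=e^{2\pi i\tau}=\rho e^{i\theta},\qquad \rho=e^{-2\pi y}\leq\frac1{27},\qquad\theta=2\pi x\in[0,\pi].
$$
Let $C_N(u)$ be the part of the matrix \eqref{factor} with $1\leq k\leq2N$ and $1\leq j\leq N$, and put $Z_N=\det(1+zC_N^*C_N)$. Then
\begin{equation}\label{szego}
\Cp_z(\tau)=\lim_{N\to\infty}\frac1N\int_0^1\log Z_N(u)\,du .
\end{equation}
Indeed, for $u\in[0,1]$ and $1\leq v\leq2$, the matrix $C_N^*C_N$ differs from the $N\times N$ section of $T_\tau(u)$ by a positive matrix of bounded trace. The averaged moments of these sections converge to those of $T_\tau$, because the entries decay like a Gaussian away from the diagonal and $(T_\tau(u)^p)_{j,j}=(T_\tau(u+vj)^p)_{0,0}$.

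A \emph{configuration} $X$ is a list of \emph{particles} $(k_r,j_r)$, $1\leq r\leq|X|$, in the index set of $C_N$, strictly increasing in both coordinates. The entries of $C$ are of the form $A_kB_jq^{-kj}$. The Cauchy--Binet formula thus gives $Z_N=\sum_XW(X)$, with
\begin{equation}\label{weight}
W(X)=|D_X|^2\prod_r z\sqrt{2y/v}\;\rho^{(k_r-u-vj_r)^2/v},\qquad D_X=\det\big(q^{k_r(j_r-j_s)}\big)_{r,s}.
\end{equation}
Only $D_X$ depends on $\theta$. We denote by $\E$ the expectation with respect to the probabilities $W(X)/Z_N$. The $r$-th \emph{gap} of $X$ has the area
$$
d_r=(k_{r+1}-k_r)(j_{r+1}-j_r)\geq1 .
$$
We set
$$
n_1(X)=\#\{r\mid d_r=1\},\qquad n_2(X)=\sum_{r:\,d_r\geq2}d_r^2\rho^{d_r-1}.
$$
Fact 3 says that $n_1$ is the gain from shearing and $n_2$ is the possible loss. Fact 4 compares the two on average.

\begin{lem}[Fact 3]
Let $\kappa=8.5\rho$ and $b=\rho+9.5\rho^2$. For every configuration, $D_X\neq0$ and the following hold.
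\begin{enumerate}
\item[(a)] $\partial_\theta\log|D_X|^2\geq2\rho\sin\theta\,\big((1-\kappa)n_1-(1+\kappa)n_2\big)$.
\item[(b)] If at most one gap adjacent to the $r$-th particle has area $1$, and $X^\circ$ is $X$ without this particle, then $|D_{X^\circ}/D_X-1|\leq b$.
\item[(c)] If $q<0$, then $\log|D_X|\geq-3.125\rho^2|X|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\phi_r=\frac12\sum_{l<r}(k_l+k_{l+1})(j_{l+1}-j_l)$. Conjugation by a diagonal matrix turns the matrix in \eqref{weight} into $M=(q^{c_{rs}})$, where $c_{rs}=k_r(j_r-j_s)+\phi_s-\phi_r$ and $q^c=e^{2\pi i\tau c}$. With $l$ running over the $L=|r-s|\geq1$ gaps between the two particles,
\begin{equation}\label{cost}
c_{rs}=\sum_l\Big|\frac{k_l+k_{l+1}}2-k_r\Big|(j_{l+1}-j_l)\geq\frac{L(L-1)}2+\sum_l\frac{d_l}2\geq\frac{3L-2}2+\sum_l\frac{d_l-1}2 .
\end{equation}
The absolute row sums of $M-1$ are at most $2\rho^{1/2}/(1-\rho^{3/2})<1$. Thus $D_X\neq0$, and
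\begin{equation}\label{walks}
\log D_X=\Tr\log M=\sum_\omega\frac{(-1)^{\ell+1}}{\ell}\,q^{e(\omega)} .
\end{equation}
The sum runs over closed walks $\omega=(r_0,\dots,r_\ell=r_0)$ with $r_i\neq r_{i+1}$, and $e(\omega)=\sum_ic_{r_ir_{i+1}}$ is an integer. Define also the integer
$$
e_0(\omega)=\sum_i\frac{3|r_{i+1}-r_i|-2}2\geq\frac\ell2 .
$$
If $r$ is the smallest index visited by $\omega$, then the $r$-th gap is crossed at least twice, and \eqref{cost} yields
\begin{equation}\label{ee}
e(\omega)\geq e_0(\omega)+d_r-1 .
\end{equation}

To count walks, let $R(\rho)=\sum_{n}R_n\rho^n$ be the sum of $\rho^{e_0(\omega)}/\ell$ over all such closed walks in $\Z$ starting at $0$. By translation, we may equally sum over those whose minimum is $0$. We have $R_1=1$, and summing the geometric series gives
\begin{align*}
R(\rho)&=-\int_0^1\log\Big(1-2\sum_{L\geq1}\rho^{(3L-2)/2}\cos2\pi L\xi\Big)d\xi\\
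&=-\log\frac{\alpha+\sqrt{\alpha^2-4\rho(1+\rho)^2}}2,\qquad\alpha=1+2\rho^2+\rho^3 .
\end{align*}
In particular $144\,(R(1/12)-1/12)\leq2.125$. For $\rho\leq1/27$, the sequence $n^2(12\rho)^n$ is nonincreasing for $n\geq2$. Hence
\begin{equation}\label{Rbounds}
\sum_{n\geq2}R_n\rho^n\leq2.125\rho^2,\qquad\sum_{n\geq2}2nR_n\rho^n\leq\sum_{n\geq2}n^2R_n\rho^n\leq\kappa\rho .
\end{equation}
The walks with $e_0=1$ cross a single gap and return. Their total contribution to \eqref{walks} is $-\sum_rq^{d_r}$.

(a) Differentiating \eqref{walks} gives
$$
\partial_\theta\log|D_X|^2=2\sum_\omega\frac{(-1)^\ell}{\ell}\,e(\omega)\,\rho^{e(\omega)}\sin\big(e(\omega)\theta\big).
$$
We use $|\sin n\theta|\leq n\sin\theta$. The walks with $e_0=1$ contribute at least $2\rho\sin\theta\,(n_1-n_2)$. For the others, note that $n^2\rho^n$ decreases for $n\geq1$ and that $e_0+d_r-1\leq e_0d_r$. So \eqref{ee} gives $e^2\rho^e\leq e_0^2\rho^{e_0}\,d_r^2\rho^{d_r-1}$. By \eqref{Rbounds}, these walks contribute at most $2\rho\sin\theta\cdot\kappa\,(n_1+n_2)$ in absolute value.

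(b) By Cramer's rule, $D_{X^\circ}/D_X=(M^{-1})_{r,r}=1+\sum(-1)^\ell q^{e(\omega)}$, where the sum is over walks starting at $r$. Those with $e_0=1$ contribute at most $\rho+\rho^2$ in absolute value. Since $\ell\leq2e_0$, the others contribute at most $\sum_{n\geq2}2nR_n\rho^n\leq8.5\rho^2$.

(c) For $q<0$ we have $-q^{d_r}\geq-\rho^2$. The other walks are covered by the first bound in \eqref{Rbounds}.
\end{proof}

\begin{lem}[Fact 4]
Let $A(\xi)=\sum_{m\geq1}(m+1)^2\xi^m=(1+\xi)/(1-\xi)^3-1$. Then $\E\,n_2\leq\Theta\,\E\,n_1$, where
$$
\Theta=\Big(\frac{1+b}{1-b}\Big)^2\Big(A(\rho^{1/v})+A(\rho^v)+\rho\,A(\rho^{1/v})A(\rho)\Big).
$$
\end{lem}

\begin{proof}
Suppose that the $r$-th gap of $X$ has the increments $(1+m,1+n)\neq(1,1)$. We close it in two ways. The configuration $X'$ arises by moving particle $r+1$ by $-(m,n)$, and $X''$ arises by moving particle $r$ by $(m,n)$. Both have $d_r=1$.

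The hypothesis of Fact 3(b) holds for the moving particle before the move. It also holds afterwards, because the gap on its other side, if there is one, has grown. Removing this particle gives the same configuration before and after, so
$$
|D_X|\leq\frac{1+b}{1-b}\min\big(|D_{X'}|,|D_{X''}|\big).
$$
Put $E_r=k_r-u-vj_r$ and $\Delta=m-vn$. Then $E_{r+1}-E_r=\Delta+1-v$, and therefore
$$
(E_{r+1}-\Delta)^2-E_{r+1}^2+(E_r+\Delta)^2-E_r^2=2\Delta(v-1).
$$
The positions of the particles have dropped out. From \eqref{weight} we obtain
$$
W(X)\leq\Big(\frac{1+b}{1-b}\Big)^2\rho^{-\Delta(v-1)/v}\sqrt{W(X')W(X'')} .
$$
Since $d_r-1=m+n+mn$, it follows that
$$
d_r^2\rho^{d_r-1}W(X)\leq\Big(\frac{1+b}{1-b}\Big)^2(1+m)^2(1+n)^2\rho^{m/v+vn+mn}\;\frac{W(X')+W(X'')}2 .
$$
For fixed $(m,n)$, the maps $(X,r)\mapsto(X',r)$ and $(X,r)\mapsto(X'',r)$ are injective. Summing over $(X,r)$ and then over $(m,n)\neq(0,0)$ proves the claim.
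\end{proof}

The quantity $\Theta$ increases with $\rho$. It also increases with $v\in[1,2]$. Indeed, $e^{-c/v}+e^{-cv}$ does so for $c\geq2$, because $\xi e^{-\xi}$ decreases for $\xi\geq1$. Evaluating at $\rho=e^{-2\pi y_0}$ and at the right endpoint of each range in \eqref{ranges}, we find
$$
\begin{array}{c|ccc}
&\text{I}&\text{II}&\text{III}\\\hline
\rho\leq&0.03625&0.02455&0.01156\\
\Theta\leq&0.46&0.49&0.59\\
(1-\kappa)/(1+\kappa)\geq&0.52&0.65&0.82
\end{array}
$$
Facts 3(a) and 4 now give
\begin{equation}\label{mono}
\partial_\theta\log Z_N=\E\,\partial_\theta\log|D_X|^2\geq0.1\,\rho\sin\theta\;\E\,n_1 .
\end{equation}

To keep strict monotonicity in the limit, we show that $\E\,n_1$ is of order $N$. First,
$$
\E|X|=z\,\partial_z\log Z_N\geq\frac{z\Tr(C_N^*C_N)}{1+z\|C_N\|^2}\geq cN,
$$
with $c>0$ independent of $N$, $u$ and $\theta$. The increments of all the gaps add up to at most $3N$. Taking $L=6/c$, all but at most $cN/2$ gaps therefore have $d_r\leq L^2$. As $\Theta\leq1$,
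$$
2\,\E\,n_1\geq\E(n_1+n_2)\geq\E\sum_r\rho^{d_r-1}\geq\rho^{L^2}\big(cN/2-1\big).
$$
Integrating \eqref{mono} in $\theta$ and $u$ and using \eqref{szego} proves Theorem \ref{shear}. \qed

\section{Proof of Theorem \ref{tall}}

With $\sigma=z/(1+z)\in(0,1)$ we have
$$
\Cp_z(\tau)=\log(1+z)-\sigma^2K_\tau(\sigma),\qquad K_\tau(\sigma)=-\sigma^{-2}\tr\log(1+\sigma H_\tau).
$$
We must show that $K_\tau>K_{\tau_0}$. Put $w=e^{-t/y_1}$ and $\xi=w_*^2$. For $y\geq y_1$, Lemma \ref{useful} gives
\begin{equation}\label{lower}
K_\tau(\sigma)\geq-\frac1{\sigma^2}\int_0^1\log(1+2\sigma w_*\cos2\pi u)\,du\geq Y(\sigma):=\xi+\frac32\xi^2\sigma^2+\frac{10}3\xi^3\sigma^4 .
\end{equation}
Within each range, $\xi$ decreases and $\xi/\eps^2$ increases with $v$. For the hexagonal lattice, $\tr H_0=0$ implies
\begin{equation}\label{Khex}
K_{\tau_0}(\sigma)=\tr\Big(H_0^2\int_0^1\frac{r\,dr}{1+\sigma rH_0}\Big),\qquad\text{and}\qquad\tr H_0^2=6\sum_O\eps^{2N(O)}\leq6.005\,\eps^2 .
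\end{equation}

\subsection{Ranges II and III}
Here $\|H_0\|\leq6\sum_O\eps^{N(O)}\leq a$, with $a=0.691$ in range II and $a=0.397$ in range III. By \eqref{Khex},
$$
K_{\tau_0}(\sigma)\leq\frac{-\log(1-a)-a}{a^2}\cdot6.005\,\eps^2 .
$$
This is at most $6.09\,\eps^2$ in range II and at most $4.16\,\eps^2$ in range III. Evaluating at $v=1.2$ and $v=1.5$ gives $\xi\geq6.19\,\eps^2$ and $\xi\geq4.5\,\eps^2$, respectively. The claim follows from \eqref{lower}.

\subsection{Range I}
Now $H_0$ may have spectrum near $-1$. By \eqref{Khex}, $K_{\tau_0}$ is a convex function of $\sigma$, so it lies below its chord over $[0,1]$. The function $Y$ lies above its tangent at $\sigma=1$. It therefore suffices to compare these two lines at the endpoints, that is, to prove
\begin{equation}\label{ends}
K_{\tau_0}(0)<\xi-\frac32\xi^2-10\xi^3\qquad\text{and}\qquad K_{\tau_0}(1)<Y(1),
\end{equation}
where the values of $K_{\tau_0}$ are understood as limits.

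At $v=1$ we have $0.1441\leq\xi\leq0.1442$ and $\xi/\eps^2\geq5.42$. Throughout range I it follows that
$$
\xi-\tfrac32\xi^2-10\xi^3\geq0.575\cdot5.42\,\eps^2>3.003\,\eps^2\geq K_{\tau_0}(0).
$$
This is the first inequality in \eqref{ends}.

For the second, let $\eta=v-1\in[0,0.2]$. We bound $Z_N$ from below at $\tau=\tau_0$, where $q=-e^{-\sqrt3\pi}$. Keep only the configurations with one particle in every column $j$, placed in a row $k$ with
$$
-v/2<k-u-vj\leq v/2 .
$$
These windows are nonempty and disjoint, and for large $N$ they lie in $[1,2N]$. The rows can thus be chosen independently. Let $r\in[0,1/2]$ be the distance from $u+vj$ to $\Z$. Apart from finitely many $u$, the window contains a row at distance $r$, a second row at distance $1-r$ exactly when $1-2r<\eta$, and no other row. By \eqref{szego}, \eqref{weight} and Fact 3(c),
$$
\Cp_z(\tau_0)\geq\log z+\frac12\log\frac{\sqrt3}v-\frac{\sqrt3\pi}{12v}+\int_0^\eta\log\big(1+e^{-\sqrt3\pi s/v}\big)\,ds-0.00012 .
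$$
Let $z\to\infty$ and use $\log(1+e^{-s})\geq\log2-s/2$. This gives
$$
K_{\tau_0}(1)\leq\frac12\log\frac v{\sqrt3}+\frac{\sqrt3\pi}{12v}-\eta\log2+\frac{\sqrt3\pi\,\eta^2}{4v}+0.00012\leq0.179-0.34\,\eta,
$$
where the last step uses $\log v\leq\eta$, $1/v\leq1-\eta/1.2$ and $\eta/v\leq1/6$.

On the other side, $Y(1)\geq0.185$ at $v=1$. Since $w=e^{-\pi v/3.5}$, $w_*\leq0.38$ and $w-4w^4\leq0.298$,
$$
\Big|\frac{d}{dv}Y(1)\Big|\leq(1+3\xi+10\xi^2)\cdot2w_*\cdot(w-4w^4)\cdot\frac\pi{3.5}\leq0.34 .
$$
Hence $Y(1)\geq0.185-0.34\,\eta>K_{\tau_0}(1)$. This proves \eqref{ends} and Theorem \ref{tall}. \qed

\end{document}
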